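# Kähler manifolds with two constant Ricci eigenvalues of arbitrary sign

Claude

*Autonomous unpublished manuscript*

**Abstract.** Apostolov, Drăghici and Moroianu proved that a compact Kähler manifold with two distinct constant non-negative Ricci eigenvalues is locally a product of Kähler–Einstein manifolds. We show that it suffices for one eigenvalue to be positive. When the larger eigenvalue is zero, we determine the universal cover and construct locally irreducible compact examples in every complex dimension $n\ge3$. When both eigenvalues are negative, we prove splitting if one eigenbundle has rank one or is holomorphic. This settles the splitting problem for $n\le3$, including the case of surfaces left open by those authors.

## 1. Introduction

Let $(M,g,J)$ be a connected Kähler manifold of complex dimension $n$ whose Ricci tensor has exactly two eigenvalues $\lambda<\mu$, both constant. We say that $M$ *splits* if the two eigenbundles are parallel. For complete $M$, this means that the universal cover is a product of Kähler–Einstein manifolds with Einstein constants $\lambda$ and $\mu$.

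### Previous results

Apostolov, Drăghici and Moroianu [ADM] proved the following.

* If $M$ is compact and $\lambda\ge0$, then $M$ splits. The proof uses Sekigawa's integral formula [Se].
* If $M$ is compact and $n=2$, then $M$ splits, except possibly when $\mu<0$ and $M$ has ample canonical bundle and positive even signature.
* For every $n\ge3$ there are irreducible non-compact homogeneous examples with $\mu<0$ and an eigenbundle of complex rank one.

They also showed that a compact non-split example with $\mu<0$ would disprove Goldberg's conjecture that compact almost Kähler Einstein manifolds are Kähler. I know of no later improvement of the two compact results. Derdzinski and Park [DP] still quote the surface theorem with its exceptional case in 2026.

### New results

We need the classical semi-flat metrics. Let $(X,\omega_X)$ be a Kähler manifold with Ricci form $\rho_X$, and let $\tau:X\to\mathfrak H_k$ be a holomorphic map to the Siegel upper half-space. On $X\times\mathbb C^k$ write $w=u+\tau(x)v$ with $u,v\in\mathbb R^k$, and put $\theta=du+\tau\,dv=dw-(d\tau)v$. Then
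$$\omega_X+\sum_a du_a\wedge dv_a=\omega_X+\tfrac i2\,{}^t\theta\wedge(\operatorname{Im}\tau)^{-1}\bar\theta$$
is a Kähler form. Call this Kähler manifold $X_\tau$. Its Ricci form is $\rho_X+i\partial\bar\partial\log\det\operatorname{Im}\tau$. This equals $\lambda\omega_X$ exactly when
$$\rho_X=\lambda\omega_X-i\partial\bar\partial\log\det\operatorname{Im}\tau. \tag{1}$$

**Theorem 1.** *Let $M$ be a compact Kähler manifold whose Ricci tensor has exactly two eigenvalues $\lambda<\mu$, both constant.*

**(a)** *If $\mu>0$, then $M$ splits, whatever the sign of $\lambda$.*

**(b)** *If $\mu=0$, the universal cover is $X_\tau\times N$. Here $X$ is complete and satisfies (1), $k\ge0$, and $N$ is a Ricci-flat Kähler manifold, possibly a point. For every $n\ge3$ there are projective examples with irreducible universal cover.*

**(c)** *If $\mu<0$, then $M$ splits provided that one of the two eigenbundles has complex rank one or is a holomorphic subbundle of $TM$.*

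*Part (a) and the structure statement in (b) also hold for complete manifolds of finite volume. If $\lambda\ge0$, completeness alone implies splitting.*

**Corollary 2.**

1. *Every compact Kähler surface with two distinct constant Ricci eigenvalues is locally a product of curves. Thus alternative (ii) of [ADM, Theorem 2] never occurs.*
2. *All compact Kähler threefolds with constant Ricci eigenvalues $\lambda<\mu$ split if and only if $\mu\ne0$.*
3. *On a compact Kähler–Einstein surface, every almost Kähler structure compatible with the metric, of either orientation, is Kähler. In complex dimension three the same holds for almost Kähler structures commuting with $J$.*

One compact case is not settled here: both eigenvalues are negative, both eigenbundles have rank at least two, and neither is holomorphic.

### Sources of the methods

The curvature computation in §2 goes back to Burns's work on Monge–Ampère foliations [Bu]; see also [KP, WW]. Section 3 adapts the algebraicity principle of Bogomolov–McQuillan [BM] and Bost [Bo] to non-compact leaves. Section 4 combines Calabi's polarization argument [Ca] with a foliated form of Corlette's semisimplicity argument [Co]. The end of §6 follows an idea of Frankel [Fr] and Nadel [Na].

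## 2. The two foliations

Let $E,F$ be the eigenbundles of $\lambda,\mu$, with complex ranks $p,q$. In §§2–6 we assume only $\lambda\neq\mu$, so their roles can be exchanged. The metric has constant scalar curvature and is therefore real analytic.

We extend $g$ bilinearly and write $\langle\,,\rangle$ for Hermitian products. Our conventions are $\omega=g(J\cdot,\cdot)$ and $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$. Thus $\operatorname{Ric}(Z,\bar Z)$ is the trace of $R(Z,\bar Z)$ on $T^{1,0}$.

As in [ADM], write $\omega=\alpha+\beta$ according to $TM=E\oplus F$. The Ricci form is $\lambda\alpha+\mu\beta$, so $\alpha$ and $\beta$ are closed. Hence $M$ is covered by analytic *product charts* $X\times Y$, with $X,Y$ balls, in which $E=TX$, $F=TY$, and $\alpha,\beta$ are symplectic forms on $X,Y$. The leaves of both foliations are complex submanifolds.

We call the sets $X\times\{y\}$ *plaques*. We write $(g_x,J_x)$ for the Kähler structure of $\{x\}\times Y$, viewed on $Y$. Its Kähler form is $\beta$ for every $x$.

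Let $\nabla$ denote the connections on $E$ and $F$ obtained by projecting the Levi-Civita connection $\nabla^M$. Along any leaf they are the Chern connections of its tangent and normal bundles. For $e\in E$ and $v\in F$ put
$$\Phi_ev=-(\nabla^M_ve)^F,\qquad \Psi_ve=-(\nabla^M_ev)^E .$$
These are shape operators of complex submanifolds. So $\Phi_e$ is symmetric, anticommutes with $J$, and satisfies $\Phi_{Je}=J\Phi_e$. For $Z\in E^{1,0}$, the operator $\Phi_Z$ kills $F^{1,0}$, maps $F^{0,1}$ to $F^{1,0}$, and has adjoint $\Phi_{\bar Z}$. We set $|\Phi|^2=\sum|\Phi_{Z_i}|^2$, where $Z_i$ is a unitary basis of $E^{1,0}$. The same applies to $\Psi$.

It follows from the definitions that $\Phi=0$ exactly when $E$ is holomorphic, and $\Psi=0$ exactly when $F$ is holomorphic. The manifold splits exactly when both vanish.

Along the $E$-leaves, $F$ has the flat Bott connection $D_ev=[e,v]^F$. In a product chart this is differentiation in $x$. We have
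$$D=\nabla+\Phi,\qquad D_eJ=-2\Phi_{Je}. \tag{2}$$
The skew and symmetric parts of the equation $D^2=0$ give, on $F$,
$$R(Z,\bar Z)=-[\Phi_Z,\Phi_{\bar Z}],\qquad (\nabla_{\bar Z'}\Phi)_Z=(\nabla_Z\Phi)_{\bar Z'}=0. \tag{3}$$
The last two expressions vanish because they are equal and have different types.

Along an $E$-leaf $L$ we have $\det T^{1,0}M=\det E^{1,0}\otimes\det F^{1,0}$, compatibly with the connections. Hence
$$\operatorname{Ric}^L(Z,\bar Z)=\lambda|Z|^2+|\Phi_Z|^2. \tag{4}$$

**Lemma 3.** *If $M$ is complete, then $\Phi$ is bounded. If also $\lambda\ge0$, then $\Phi=0$.*

*Proof.* The universal cover $\tilde L$ of an $E$-leaf is complete, and has $\operatorname{Ric}\ge\lambda$ by (4). Trivialize $F$ over $\tilde L$ using $D$. By (2), the subspace $F_x^{0,1}$ depends holomorphically on $x\in\tilde L$.

Fix $x_0$. Since every $J_x$ is compatible with $\beta$, the space $F^{0,1}_x$ is the graph of a map $b(x):F^{0,1}_{x_0}\to F^{1,0}_{x_0}$ of operator norm less than one. At $x_0$ we have $db(Z)=\Phi_Z$.

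By Yau's Schwarz lemma [Y1], a holomorphic function $f$ with $|f|<1$ on a complete Kähler manifold with $\operatorname{Ric}\ge-c$, $c\ge0$, satisfies $|df|^2\le Cc$ for a dimensional constant $C$. Apply this to the entries of $b$. ∎

Applying Lemma 3 to both foliations proves the last sentence of Theorem 1.

**Integration along leaves.** The volume form of $M$ is the product of the leaf volume $\alpha^p/p!$ and the transverse volume $\beta^q/q!$. Let $V$ be a Borel section of $E$ which is smooth on plaques. If $V$ and its leafwise divergence are locally bounded, Fubini's theorem and a partition of unity give
$$\int_M\chi\operatorname{div}_EV=-\int_M d\chi(V) \tag{5}$$
for compactly supported Lipschitz $\chi$. On a complete manifold we use cutoffs $\chi_R\uparrow1$ with $|d\chi_R|\le 1/R$.

Let $\Delta_E=\sum\partial\bar\partial(\cdot)(Z_i,\bar Z_i)$. For a Hermitian bundle which is holomorphic along the $E$-leaves, let $\mathcal K_E=\sum R(Z_i,\bar Z_i)$ be the trace of its leafwise Chern curvature. Define $\mathcal K_F$ similarly.

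**Lemma 4.** *Let $M$ be compact.*

1. *If $u$ is integrable, $f$ is bounded, and $\Delta_Eu\ge f$ as distributions on almost every plaque, then $\int_Mf\le0$.*
2. *If $s\not\equiv0$ is a real analytic section which is holomorphic along the $E$-leaves, then $\int_M\langle\mathcal K_Es,s\rangle/|s|^2\ge0$.*

*Proof.* Take a partition of unity $\chi_j$ subordinate to product charts. Then $\int\chi_jf\le\int u\,\Delta_E\chi_j$, and summing proves the first statement. For the second, $\log|s|^2$ is integrable by analyticity. It satisfies the Poincaré–Lelong inequality $\Delta_E\log|s|^2\ge-\langle\mathcal K_Es,s\rangle/|s|^2$ on almost every plaque. ∎

## 3. An eigenbundle of rank one

**Proposition 5.** *If $M$ is compact, $q=1$ and $\mu<0$, then $\Phi=0$.*

*Proof.* In this proof $E,F,T^*M$ denote the bundles of type $(1,0)$. We identify $F^*$ with the annihilator of $E$, and $E^*$ with that of $F$. Suppose $\Phi\not\equiv0$.

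**Step 1: a family of curves.** Locally $\beta=i\partial\bar\partial\varphi$ with $\varphi$ real analytic. Glue the local cotangent bundles using translations by the holomorphic forms $\partial(\varphi-\varphi')$. This gives a holomorphic affine bundle $\mathbb A\to M$, modelled on $T^*M$, with a global real analytic section $\sigma=\partial\varphi$. The section $\sigma$ is holomorphic along the $E$-leaves, and the image of $\bar\partial\sigma$ is $F^*$.

Complexify $\varphi$ to $\varphi(z,\bar w)$. The matrix $\partial_z\partial_{\bar w}\varphi$ has rank one on the diagonal, hence also near it. So the image of
$$(z,\bar w)\longmapsto\big(z,\partial_z\varphi(z,\bar w)\big)$$
is locally a complex submanifold $H\subset\mathbb A$ of dimension $n+1$, submersive over $M$. Polarization gives the following uniqueness property:

$(*)$ A holomorphic germ on $H$ which vanishes on $\sigma(M)$ is zero.

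Thus $H$ is the smallest complex analytic germ containing $\sigma(M)$, and the local germs agree on overlaps.

We have $\sigma^*T_{H/M}=F^*\subset T^*M$. Along an $E$-leaf, $\sigma^*T^*_{H/M}$ is therefore the normal bundle $F$. By (3) it has $\mathcal K_E=-|\Phi|^2$.

In suitable local coordinates,
$$H=\{(z,\xi(z,t)):z\in U,\ t\in\mathbb D\},$$
where $U$ is a ball, $\mathbb D$ is the unit disc, $\xi=(\xi_1,\dots,\xi_n)$ is holomorphic, and $\xi_1$ is a non-constant affine function of $t$ alone.

**Step 2: the curves are algebraic.** Let $\mathcal P_m$ be the holomorphic bundle of polynomials of degree at most $m$ on the fibres of $\mathbb A$. Then $\mathcal P_m=S^m\mathcal P_1$. A fixed Hermitian metric on $\mathcal P_1$ induces a metric on $\Lambda^r\mathcal P_m^*$ with $\mathcal K_E\le c\,rm$, where $c$ is independent of $r$ and $m$.

Suppose that $r$ polynomials of degree at most $m$ are linearly independent on some curve $\xi(z,\mathbb D)$. Then the Wronskian
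$$f_1\wedge\dots\wedge f_r\longmapsto\det\big(\partial_t^{\,j-1}f_i\big)_{i,j=1}^r\;dt^{\otimes r(r-1)/2}$$
is not identically zero on $H$. It is independent of the coordinate $t$. By $(*)$, its pull-back by $\sigma$ is a non-zero real analytic section of $\Lambda^r\mathcal P_m^*\otimes F^{r(r-1)/2}$, holomorphic along the $E$-leaves. Lemma 4 gives
$$\frac{r(r-1)}2\int_M|\Phi|^2\le c\,rm\operatorname{vol}(M).$$
Hence $r\le1+c'm$.

The number of monomials $t^a\xi_j^b$ with $a+b\le m$ grows quadratically. For a fixed large $m$ they are therefore linearly dependent for every $z$. Their matrix of Taylor coefficients in $t$ then has a kernel over the fraction field $\Bbbk$ of $\mathcal O(U)$. So each $\xi_j$ is algebraic over $\Bbbk(t)$.

The field $\Bbbk(t,\xi_2,\dots,\xi_n)\subset\Bbbk((t))$ is the function field of a geometrically irreducible curve over $\Bbbk$. Apply generic smoothness to its smooth projective model. There is a set $U'\subset U$, the complement of a proper analytic subset, over which the following hold.

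* The normalizations $C_z$ of the irreducible affine curves containing $\xi(z,\mathbb D)$ have compactifications $\bar C_z$ forming a smooth projective family.
* The non-empty sets $\bar C_z\setminus C_z$ form a finite unramified cover of $U'$.

The map $\xi$ lifts holomorphically to the normalization over $U'\times\mathbb D$. The lift embeds $\mathbb D$ in each $C_z$, because $\xi_1$ is injective. The genus and the number of punctures agree on overlapping charts, so they are the same in all charts.

**Step 3: $C_z\cong\mathbb C$ for $z\in U'$.** Suppose not. Define an intrinsic pseudometric $\sum|\zeta_j|^2$ on $C_z$ as follows.

* If the genus is positive, let $\zeta_j$ be an $L^2$-orthonormal basis of the holomorphic 1-forms on $\bar C_z$.
* If the genus is zero, there are at least two punctures. Let $\zeta_j$ run over the forms whose only poles are simple poles, with residues $1$ and $-1$, at an ordered pair of punctures.

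Write this pseudometric as $\kappa(z,t)|dt|^2$ on $U'\times\mathbb D$.

The function $\log\kappa$ is plurisubharmonic. In genus zero this holds because $\kappa$ is locally a sum of squared moduli of holomorphic functions. In positive genus, the bundle of holomorphic 1-forms with its $L^2$ metric is semipositive, by Griffiths's theorem (see [Be]). The function $\kappa$ is the squared norm of a holomorphic section of the dual bundle, namely evaluation at $(z,t)$, so the claim follows.

Moreover $\kappa\le C(1-|t|)^{-2}$, uniformly in $z$. In positive genus this follows from the mean value inequality on the embedded disc. In genus zero, each $\zeta_j$ equals $d\log\phi$ with $\phi$ univalent and nowhere zero on $\mathbb D$. Koebe's theorem then gives $|\phi'/\phi|\le4/(1-|t|)$.

Therefore $\log\kappa$ extends uniquely as a plurisubharmonic function to $U\times\mathbb D$, and the extended pseudometrics agree on overlaps. Evaluating them on unit vectors of $\sigma^*T_{H/M}$ gives a bounded function $u\ge0$ on $M$. By $(*)$, $u>0$ almost everywhere.

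Locally $u=(\kappa\circ\sigma)\,\|dt\|^2$, where $dt$ is a leafwise holomorphic frame of $F$. So $\Delta_E\log u\ge|\Phi|^2$ on almost every plaque, and consequently $\Delta_Eu\ge|\Phi|^2u$. Lemma 4 gives $\int|\Phi|^2u\le0$, a contradiction.

**Step 4: a twisted holomorphic 1-form.** For $z\in U'$, let $s(z,\cdot)$ be the affine coordinate on $C_z\cong\mathbb C$ normalized by $s(z,0)=0$ and $\partial_ts(z,0)=1$. It is holomorphic on $U'\times\mathbb D$ and univalent in $t$. Koebe's bound $|s|\le|t|/(1-|t|)^2$ shows that it extends holomorphically to $U\times\mathbb D$. By Hurwitz's theorem it remains univalent for every $z\in U$.

Thus $(z,s)$ are coordinates on $H$. Two facts hold over $U'$, and hence everywhere by continuity:

* $\xi$ is a polynomial in $s$, whose generic degree $d\ge1$ is independent of the chart;
* two such coordinates are related by $s'=a(z)s+b(z)$, with $a$ holomorphic and nowhere zero.

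The frames $\partial_s$ therefore define a holomorphic line bundle $\Lambda$ on $M$. As a smooth complex line bundle, $\Lambda\cong\sigma^*T_{H/M}=F^*$. The derivatives $\partial_s^d\xi$ define a non-zero section
$$\eta\in H^0(M,T^*M\otimes\Lambda^{-d}).$$
If $d=1$, then $\eta$ spans $F^*$, so $E$ is holomorphic and $\Phi=0$. Hence $d\ge2$.

**Step 5: degrees along the other foliation.** For a line bundle, $\int_M\mathcal K_F$ is a fixed multiple of $c_1\cdot[\alpha]^p$. It thus takes the same value $\ell$ on $\Lambda$ and on $F^*$. By the analogue of (4),
$$\ell=\int_M(-\mu-|\Psi|^2).$$
We now apply Lemma 4 along the $F$-leaves.

If $\eta|_F\not\equiv0$, it is a leafwise holomorphic section of $F^*\otimes\Lambda^{-d}$. So $(1-d)\ell\ge0$.

If $\eta|_F\equiv0$, then $\eta$ is a leafwise holomorphic section of $E^*\otimes\Lambda^{-d}$. Let $v$ be a local unit section of $F$. Differentiating $\eta(v)=0$ in antiholomorphic $E$-directions gives $\eta\circ\Psi_v=0$. By the analogue of (3), the operator $\mathcal K_F$ of $E^*$ therefore annihilates $\eta$. So $-d\ell\ge0$.

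In both cases $\ell\le0$. Since $\mu<0$, this forces $\Psi\not\equiv0$. By (3), $v\mapsto\Psi_v$ is a leafwise holomorphic section of $F^*\otimes S^2E$, and the curvature of $S^2E$ sends $\Psi_v$ to $-2\Psi_v\Psi_{\bar v}\Psi_v$. Lemma 4 now gives
$$\ell\ge2\int_M\frac{|\Psi_{\bar v}\Psi_v|^2}{|\Psi|^2}>0,$$
a contradiction. ∎

## 4. A transverse connection

In this section $M$ is complete, has finite volume, and satisfies $\Psi=0$. In a product chart, $J|_E$ is then independent of $y$, so $X$ is a Kähler manifold. Endomorphisms act on tensors as derivations, unless they are described as group elements.

**Lemma 6.** *Let $S$ be a Borel family of subspaces of a finite sum of complexified tensor bundles of $F$. Suppose $S$ is $D$-parallel along every $E$-leaf. Then on almost every plaque $S$ is $\Phi$-invariant and $\nabla$-parallel. In particular, $\Phi$ annihilates every smooth $D$-parallel tensor on $M$.*

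*Proof.* Let $\Pi$ be the orthogonal projection onto $S$, and put $A_e=(1-\Pi)\Phi_e\Pi$. By (2), $\nabla_e\Pi=-A_e-A_e^*$. Let $V=\sum\operatorname{tr}(\Pi\Phi_{e_i})e_i$, where $e_i$ is a real orthonormal basis of $E$. By (3), $\sum(\nabla_{e_i}\Phi)_{e_i}=0$. Hence
$$\operatorname{div}_EV=-2\sum|A_{e_i}|^2 .$$
Both $V$ and its divergence are bounded, by Lemma 3. Since the volume is finite, (5) with $\chi=\chi_R$ and $R\to\infty$ gives $A=0$ almost everywhere. This proves the first claim. For a $D$-parallel tensor $T$, apply it to the line spanned by $(T,1)$ in the sum with the trivial bundle. ∎

Fix a product chart. Let $\mathfrak g$ be the complex Lie algebra of endomorphism fields on $Y$ generated by the differences $J_x-J_{x'}$.

**Proposition 7.**

1. *The algebra $\mathfrak g$ is finite-dimensional and semisimple, possibly zero. Evaluation at each $y\in Y$ is injective on $\mathfrak g$. Each $J_x$ normalizes $\mathfrak g$, and $\Phi_Z\in\mathfrak g$ for every $Z\in T^{1,0}_xX$.*
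2. *There is an analytic connection $\nabla^0$ on $TY$ for which $\beta$ and all the $J_x$ are parallel, and whose torsion, curvature and all their covariant derivatives are annihilated by $\mathfrak g$.*

*Proof.* We use the following observation twice. If a subbundle over a plaque is $D$-parallel and $\Phi$-invariant, then so is its image under the group element $e^{tJ}$. Indeed, $\nabla J=0$ and $e^{tJ}\Phi_ee^{-tJ}=\Phi_{e^{2tJ}e}$.

**Step 1: the pointwise algebra.** Let $\mathfrak g_y\subset\mathfrak{sp}(T_yY)_{\mathbb C}$ be the evaluation of $\mathfrak g$ at $y$. By (2), it is the smallest Lie algebra containing all the operators $\Phi_e$ along $X\times\{y\}$. The observation and this minimality show that each $J_x$ normalizes $\mathfrak g_y$. For fixed $x$, write
$$\mathfrak g_y=\mathfrak g_y^-\oplus\mathfrak g_y^0\oplus\mathfrak g_y^+$$
for the eigenspaces of $\operatorname{ad}J_x$ with eigenvalues $-2i,0,2i$. Elements of $\mathfrak g_y^+$ kill $T^{1,0}$ and map $T^{0,1}$ to $T^{1,0}$.

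The algebra $\mathfrak g_y$ is closed under the adjoint $\xi^*=J_x\bar\xi J_x$, so it is reductive. Its centre is graded. A central element of $\mathfrak g_y^\pm$ is both normal and nilpotent, hence zero. So every central element $\zeta$ commutes with every $J_x$. It is then trace-orthogonal to all the $\Phi_e$ and to all commutators in $\mathfrak g_y$. In particular $\operatorname{tr}(\zeta\zeta^*)=0$. Thus $\mathfrak g_y$ is semisimple.

**Step 2: a finite-dimensional space of forms.** Choose nowhere zero $(q,0)$-forms $\Omega_x$ on $(Y,J_x)$ depending holomorphically on $x$. By (3) and (4),
$$\partial\bar\partial\log|\Omega_x(y)|^2\,(Z,\bar Z)=-|\Phi_Z|^2=\lambda|Z|^2-\operatorname{Ric}^X(Z,\bar Z).$$
The right side is independent of $y$. So $\log|\Omega_x(y)|^2-\log|\Omega_x(y_0)|^2$ is pluriharmonic in $x$. After multiplying $\Omega$ by a function holomorphic in $x$, we may assume that $|\Omega_x(y)|$ is independent of $y$.

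Define an indefinite Hermitian form on $q$-covectors by $i^{q^2}w\wedge\bar w'=(w,w')\,\beta^q/q!$. The function $(\Omega_x(y),\Omega_{x'}(y))$ is holomorphic in $x$ and antiholomorphic in $x'$. It is independent of $y$ when $x=x'$, and therefore for all $x,x'$. So $(\,,)$ takes constant values on the span $\mathcal W$ of the forms $\Omega_x$.

Let $\mathcal Q\subset\mathcal W\otimes\mathcal W$ be the span of the $\Omega_x\otimes\Omega_x$. Let $W_y,Q_y$ be the evaluations of $\mathcal W,\mathcal Q$ at $y$. By the identity theorem they do not change when $X$ is shrunk. They thus define global $D$-parallel families on $M$. These families are Borel, being spanned locally by countably many smooth sections.

By Lemma 6, $W_y$ and $Q_y$ are $\Phi$-invariant for almost every $y$. They are the smallest $D$-parallel families containing the $J$-invariant lines $\mathbb C\Omega_x$ and $\mathbb C\,\Omega_x\otimes\Omega_x$. By the observation, for almost every $y$ they are invariant under every $J_x$.

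For such $y$, the space $W_y$ consists of primitive forms and is the sum of its components $W_y^k$ of type $(q-k,k)$. The Hodge–Riemann relations show that $(\,,)$ is non-degenerate on $W_y$. An element of the radical of $\mathcal W$ therefore vanishes at almost every $y$, and is zero.

An element of $\mathcal W$ which vanishes at one point lies in the radical. Hence evaluation $\mathcal W\to W_y$ is an isomorphism for *every* $y$. By continuity, $W_y$ and $Q_y$ are invariant under all $J_x$, and so under $\mathfrak g_y$, for every $y$.

**Step 3: each $J_x$ preserves $\mathcal W$.** Fix $x$ and write $\Omega=\Omega_x$. The subspace $\sum_k(\mathfrak g_y^+)^k\Omega$ of $W_y$ is invariant under $J_x$. By the Poincaré–Birkhoff–Witt theorem it is also invariant under $\mathfrak g_y$, and hence under every $J_{x'}$. The multiplicities of the eigenvalues of $J_{x'}$ on it are constant in $x'$, so it contains every $\Omega_{x'}(y)$. Consequently
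$$W_y^k=(\mathfrak g_y^+)^k\,\Omega(y). \tag{6}$$

Consider the set
$$\mathcal C=\{w\in\mathcal W:\ w\otimes w\in\mathcal Q,\ (w,\Omega)=(\Omega,\Omega)\}.$$
We claim that its evaluation at $y$ is $\exp(\mathfrak g_y^+)\Omega(y)$. It contains this orbit because $W_y$ and $Q_y$ are invariant.

Conversely, let $w\in\mathcal C$. The Plücker quadrics, viewed as linear forms on the tensor square, vanish on $Q_y$. So $w(y)$ is decomposable, with $(q,0)$-part $\Omega(y)$. It therefore equals $e^B\Omega(y)$ for some $B:T^{0,1}\to T^{1,0}$. Its component $B\Omega(y)$ lies in $W_y^1$, and $B\mapsto B\Omega(y)$ is injective. By (6), $B\in\mathfrak g_y^+$. This proves the claim.

Thus $\mathcal C$ is a submanifold of $\mathcal W$. By (6), the span of the derivatives of orders $0,\dots,k$ of a parametrization of $\mathcal C$ at $\Omega$ evaluates to $W^0_y\oplus\dots\oplus W_y^k$. So this filtration of $\mathcal W$ is independent of $y$. Taking orthogonal complements for $(\,,)$ shows that the grading is too. Hence $J_x\mathcal W\subset\mathcal W$.

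**Step 4: proof of the first statement.** Let $\hat{\mathfrak g}$ consist of the smooth fields $\xi$ with $\xi(y)\in\mathfrak g_y$ for all $y$, such that $\xi$ and $\bar\xi$ preserve $\mathcal W$. By Steps 1 and 3, it contains $\mathfrak g$ and is normalized by each $J_x$.

Suppose $\xi\in\hat{\mathfrak g}$ vanishes at one point. By Step 2, $\xi$ and $\bar\xi$ then annihilate every $\Omega_x$ everywhere. So $\xi$ preserves both eigenbundles of every $J_x$. It is therefore central in every $\mathfrak g_y$, and $\xi=0$.

Since $\mathfrak g\to\mathfrak g_y$ is onto, we get $\hat{\mathfrak g}=\mathfrak g\cong\mathfrak g_y$. Finally, $\Phi_Z\in\mathfrak g$ by (2) and finite-dimensionality.

**Step 5: the connection.** Fix $x$, and let $\nabla$ be the Levi-Civita connection of $g_x$. For $v\in T_yY$, the map $\xi\mapsto\nabla_v\xi$ is a 1-cocycle of $\mathfrak g$ with values in $\mathfrak{sp}=\mathfrak{sp}(T_yY)_{\mathbb C}$. By Whitehead's lemma, $\nabla_v\xi=[\xi,a_v]$ for a unique $a_v$ in $[\mathfrak g_y,\mathfrak{sp}]$, the complement of the invariants. By uniqueness, $a$ is real and analytic.

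Apply this equation to $[J_x,\xi]\in\mathfrak g$ and use $\nabla J_x=0$. It follows that $[J_x,a_v]$ commutes with $\mathfrak g_y$. It also lies in $[\mathfrak g_y,\mathfrak{sp}]$, so it is zero. Thus $\nabla+a$ makes $\beta$, $J_x$ and the elements of $\mathfrak g$ parallel, and hence every $J_{x'}$.

Connections with this property form an affine space over the sections of $T^*Y\otimes\mathfrak c$. Here $\mathfrak c\subset\mathfrak{sp}(TY)$ is the common centralizer of the $J_{x'}$. It is a subbundle, being parallel for $\nabla+a$. Adding $b$ to a connection changes its torsion by $\delta b(v,w)=b_vw-b_wv$. The map $\delta$ is injective because $\mathfrak c\subset\mathfrak{so}(g_x)$. So exactly one of these connections has torsion $g_x$-orthogonal to $\delta(T^*Y\otimes\mathfrak c)$. Call it $\nabla^0$.

The subspace $\delta(T^*Y\otimes\mathfrak c)$ is invariant under the group element $J_x$. Its $g_x$-orthogonal complement therefore equals its orthogonal complement for the pairing induced by $\beta$. Hence $\nabla^0$ is independent of $x$. It is also unchanged when the chart is shrunk, because by analyticity $\mathfrak c$ is unchanged.

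The torsion and curvature of $\nabla^0$, and their covariant derivatives, thus define global $D$-parallel tensors on $M$. By Lemma 6 they are annihilated by $\Phi$, and hence by $\mathfrak g$. ∎

## 5. A non-negative eigenvalue

Keep the hypotheses of §4. Fix $x$, let $\mathfrak g^+$ be the $2i$-eigenspace of $\operatorname{ad}J_x$ on $\mathfrak g$, and let $\nabla$ be the Levi-Civita connection of $g_x$.

**Lemma 8.** *Every $B\in\mathfrak g^+$ satisfies $|\nabla^{0,1}B|^2=3|\nabla^{1,0}B|^2$.*

*Proof.* The singular values of $B$ are constant, since $B$ and $g_x$ are $\nabla^0$-parallel. The space $\mathfrak g^+$ is closed under
$$[[B,\bar B'],B'']=B\bar B'B''+B''\bar B'B,$$
so it contains all the odd powers $B(\bar BB)^k$. By interpolation, $B=\sum s_jB_j$, where the $B_j\in\mathfrak g^+$ are partial isometries with mutually orthogonal supports. A Hermitian form which vanishes on all $B_j$ and all $B_j+e^{i\theta}B_k$, $j\neq k$, vanishes on $B$. We may therefore assume $B\bar BB=B$.

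At a point, use Takagi's factorization to choose a unitary basis $e_A$ of $T^{1,0}Y$ with $B\bar e_a=e_a$ for Latin indices and $B\bar e_\nu=0$ for Greek indices. Capital indices are arbitrary. The components $B_{AC}=g_x(B\bar e_A,\bar e_C)$ are symmetric. We derive three sets of constraints on $\nabla B$.

First, differentiating $B\bar BB=B$ gives
$$\nabla B_{\nu\kappa}=0,\qquad \nabla_\nu B_{ab}=-\overline{\nabla_{\bar\nu}B_{ab}}.$$

Second, let $T$ be the torsion of $\nabla^0$. The group element $\exp(\pi i[B,\bar B])$ is $-1$ on $e_a,\bar e_a$ and $+1$ on $e_\nu,\bar e_\nu$. It fixes $g_x$ and $B$, and it fixes $T$ by Proposition 7. By the Koszul formula it fixes $\nabla-\nabla^0$, and hence $\nabla B$. So all components of $\nabla B$ with an odd number of Latin indices vanish.

Third, $T^{0,1}Y$ is $\nabla^0$-parallel and involutive, so it is closed under $T$. The group element $e^{sB}=1+sB$ is $\nabla^0$-parallel and fixes $T$. Hence $(1+sB)T^{0,1}Y$ is involutive for every $s$. Computing brackets with $\nabla$, and comparing the coefficients of $s$ and $s^2$, gives
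$$(\nabla_{\bar v}B)\bar w=(\nabla_{\bar w}B)\bar v,\qquad(\nabla_{B\bar v}B)\bar w=(\nabla_{B\bar w}B)\bar v$$
for $\bar v,\bar w\in T^{0,1}Y$. Thus $\nabla_{\bar A}B_{CD}$ is totally symmetric, and $\nabla_aB_{\nu C}=0$.

The only components that can be non-zero are therefore $\nabla_\nu B_{ab}$ and
$$\nabla_{\bar\nu}B_{ab}=\nabla_{\bar a}B_{\nu b}=\nabla_{\bar a}B_{b\nu}=-\overline{\nabla_\nu B_{ab}}.$$
The lemma follows. ∎

**Proposition 9.** *Let $M$ be complete of finite volume. If $\mu>0$, then $M$ splits. If $\mu=0$, its universal cover is $X_\tau\times N$ as in Theorem 1(b).*

*Proof.* By Lemma 3, $\Psi=0$. So §4 applies, and by the analogue of (4) each $g_x$ is Einstein with constant $\mu$.

Take a unitary basis $Z_i$ of $T_x^{1,0}X$ and put $B_i=\Phi_{Z_i}\in\mathfrak g^+$. Define
$$\zeta(v)=\sum_i\langle\nabla_vB_i,B_i\rangle\quad(v\in F),\qquad G^2=\sum_i|\nabla B_i|^2 ,$$
with derivatives taken along $Y$. These do not depend on the basis, so they are defined on all of $M$. Let $V=\sum_A\big(\zeta(\bar e_A)e_A-\zeta(e_A)\bar e_A\big)$.

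The operator $\sum R(e_A,\bar e_A)$ acts on $S^2T^{1,0}Y$ as $2\mu$. Using Lemma 8, we obtain
$$\begin{aligned}\operatorname{div}_FV=\sum_Ad\zeta(e_A,\bar e_A)&=2\mu|\Phi|^2+\sum_i\big(|\nabla^{0,1}B_i|^2-|\nabla^{1,0}B_i|^2\big)\\&=2\mu|\Phi|^2+\tfrac12G^2 .\end{aligned}$$
By Lemma 3, $|V|\le CG$. Integrating against $\chi_R^2$ and using the Cauchy–Schwarz inequality gives
$$\int_M\chi_R^2\big(2\mu|\Phi|^2+\tfrac14G^2\big)\le C'R^{-2}\operatorname{vol}(M).$$
Hence $G=0$ and $\mu\Phi=0$. This proves the case $\mu>0$.

Now let $\mu=0$. Blumenthal and Hebda [BH] proved the following: if a complete Riemannian manifold has a totally geodesic foliation with integrable orthogonal complement, then its universal cover is a product whose factor foliations are the two given ones. So $\tilde M=X\times Y$ globally. The factor $X$ and all the metrics $g_x$ are complete.

Since $G=0$, the $x$-derivatives of $g_x$ are parallel for $g_x$. The Levi-Civita connection of $g_x$ is therefore independent of $x$.

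Fix $x_0$, and write the de Rham decomposition of $(Y,g_{x_0})$ as $\mathbb R^{2k}\times N$, where $N$ has no flat factor. Write $g_x=g_{x_0}(A_x\cdot,\cdot)$, so that $J_x=J_{x_0}A_x$. The endomorphism $A_x$ is parallel and positive. It preserves each de Rham factor and is a scalar on each irreducible factor of $N$. Since $J_x^2=-1$, these scalars equal $1$. Thus $N$ is a Kähler factor of $\tilde M$.

On $\mathbb R^{2k}$, each $J_x$ is a constant complex structure compatible with $\beta=\sum du_a\wedge dv_a$. Its $(1,0)$-forms are spanned by the entries of $du+\tau(x)dv$, for a unique $\tau(x)\in\mathfrak H_k$. The map $\tau$ is holomorphic because $F^{0,1}_x$ is holomorphic in $x$. Hence $\tilde M=X_\tau\times N$, and the Ricci condition is (1). ∎

## 6. A holomorphic eigenbundle with negative eigenvalue

**Proposition 10.** *If $M$ is compact, $\Psi=0$ and $\mu<0$, then $\Phi=0$.*

*Proof.* Let $\mathfrak k$ be the Lie algebra of real holomorphic Killing fields on $\tilde M$ tangent to $F$. Local Killing fields on a simply connected analytic Riemannian manifold extend globally [No]. Killing fields also preserve $E$. So in a product chart, $\mathfrak k$ is the algebra of vector fields on $Y$ preserving $\beta$ and every $J_x$.

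Suppose $\Phi\not\equiv0$. Choose the chart and the point $x$ so that $\mathfrak g^+\neq0$.

**Step 1: $\mathfrak k$ has a non-zero radical.** For an analytic connection, a linear automorphism of a tangent space which preserves the torsion, the curvature and all their derivatives is the differential of a local affine transformation [KN, Ch. VI, Theorem 7.2].

Take $Y$ to be a small convex neighbourhood for $\nabla^0$. By Proposition 7, for each real $\xi\in\mathfrak g$ and each $y\in Y$ there is an affine vector field $\xi^y$ which vanishes at $y$ and has linear part $\xi(y)$. It is linear in normal coordinates at $y$. We have
$$\mathcal L_{\xi^y}\beta=0,\qquad\mathcal L_{\xi^y}J_x=-[\xi,J_x], \tag{7}$$
because both sides are parallel and agree at $y$.

By (7), $\xi^y-\xi^{y'}\in\mathfrak k$. Evaluate this field at $y$ and differentiate in $y'$ at $y'=y$. This shows that the space $\mathfrak k(y)$ of values at $y$ contains $\xi(T_yY)$.

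Elements of $\mathfrak k$ preserve every field in $\mathfrak g$. So (7) also shows that $\xi^y$ normalizes $\mathfrak k$. The formula $\xi\cdot K=[K,\xi^y]$ defines an action of $\mathfrak g$ on $\mathfrak k_{\mathbb C}$ by derivations, and evaluation at $y$ is equivariant.

The action on the kernel of evaluation is trivial. Indeed, if $K(y)=0$, the linear part of $K$ commutes with $\xi(y)$, so the Killing field $[K,\xi^y]$ has zero 1-jet at $y$. By complete reducibility, $\mathfrak k_{\mathbb C}$ is the sum of a trivial module and $\mathfrak k(y)_{\mathbb C}$.

Take $0\ne B\in\mathfrak g^+$. On $T_yY\otimes\mathbb C$ we have $B^2=0$ and $B\bar B\ne0$. The image of $\bar B$ lies in $\mathfrak k(y)_{\mathbb C}$. So $B$ acts on $\mathfrak k_{\mathbb C}$ as a non-zero derivation of square zero.

A semisimple Lie algebra has no such derivation. It would be $\operatorname{ad}e$ with $e\neq0$ nilpotent, and a Jacobson–Morozov triple $(e,h,f)$ has $(\operatorname{ad}e)^2f=-2e$. Hence the radical of $\mathfrak k$ is non-zero.

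**Step 2: the contradiction.** The last non-zero term $\mathfrak a$ of the derived series of the radical is abelian and invariant under deck transformations. Let $K_1,\dots,K_m$ be a basis of $\mathfrak a$.

These fields are linearly independent at any point $P$ where $\dim\mathfrak a(P)$ is maximal. To see this, let $K\in\mathfrak a$ vanish at $P$. By maximality, $(\nabla^MK)_P$ has image in $\mathfrak a(P)$. By commutativity it kills $\mathfrak a(P)$. It is thus skew-symmetric with square zero, so it vanishes, and $K=0$.

The space $\mathfrak a(P)$ is also isotropic. For $K,K'\in\mathfrak a$, the trace of $\nabla^MK$ on $T^{1,0}$ is invariant under $K'$. Taking this trace in the Killing identity $\nabla^M_{K'}\nabla^MK=R(K',K)$ gives $\mu\,\omega(K',K)=0$.

It follows that
$$s=K_1^{1,0}\wedge\dots\wedge K_m^{1,0}$$
is a non-zero holomorphic section of $\Lambda^mT^{1,0}\tilde M$. It takes values in $\Lambda^mF^{1,0}$, where the Ricci endomorphism acts as $m\mu$. Bochner's inequality gives
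$$\operatorname{tr}_\omega i\partial\bar\partial\log|s|^2\ge-m\mu>0\qquad\text{where }s\ne0 .$$

Each deck transformation $\gamma$ multiplies $|s|^2$ by a constant $c(\gamma)>0$. By Hodge theory there is a harmonic function $h$ on $\tilde M$ with $\gamma^*h=h+\log c(\gamma)$ for all $\gamma$. Then $e^{-h}|s|^2$ descends to $M$. At its maximum we contradict the displayed inequality. ∎

## 7. Compact examples and conclusion

**Proposition 11.** *For every $n\ge3$ there is a projective $n$-fold with a Kähler metric whose Ricci eigenvalues are $-1$ and $0$ and whose universal cover is irreducible.*

*Proof.* We start from Kuga's family of abelian surfaces over a compact Shimura curve. Let $\mathcal O\subset M_2(\mathbb R)$ be an order in an indefinite quaternion division algebra over $\mathbb Q$. Let $\Gamma$ be a torsion-free subgroup of finite index in its units of norm one. Then $C=\Gamma\backslash\mathfrak H_1$ is a compact curve of genus at least two.

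On $\mathfrak H_1\times\mathbb C^2$ write $w=u+zv$, and identify $(u,v)$ with the matrix whose rows are $u$ and $-v$. The action
$$(z,w)\mapsto\Big(\frac{az+b}{cz+d},\frac w{cz+d}\Big)$$
is left multiplication on this matrix. Hence $\Gamma\ltimes\mathcal O$ acts holomorphically and preserves $\beta=\sum du_a\wedge dv_a$. The quotient is Kuga's smooth projective family $\mathcal A\to C$. The form $\vartheta=-2i\partial\bar\partial\log\operatorname{Im}z$ descends to a positive form on $C$.

Put $p=n-2$. We choose a $p$-fold $S$ with ample canonical bundle and a surjection $f:S\to C$. If $p=1$, take $S=C$. If $p\ge2$, take a Lefschetz pencil of hypersurfaces of degree $p+2$ in $\mathbb P^p$. Pull its total space back by a non-constant map $C\to\mathbb P^1$ which is unramified over the singular members. The resulting hypersurface $S\subset C\times\mathbb P^p$ is smooth and connected, and $K_S$ is ample by adjunction. The critical set of $f$ is finite and non-empty.

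The class $2\pi c_1(K_S)+[f^*\vartheta]$ is Kähler. By the Aubin–Yau theorem [Y2], it contains a Kähler form with
$$\rho_S=-\omega_S+f^*\vartheta .$$
Give $M=S\times_C\mathcal A$ the Kähler form $\omega_S+\beta$. Its universal cover is $X_\tau$, with $X=\tilde S$ and $\tau=\tilde f\cdot I_2$. Equation (1) holds with $\lambda=-1$.

Suppose $\tilde M$ is reducible. It is then a non-trivial Kähler product $M_1\times M_2$. Correspondingly $E=E_1\oplus E_2$ and $F=F_1\oplus F_2$, and $\Phi_Z$ kills $F_{3-j}$ for $Z\in E_j^{1,0}$. By (2), $\Phi_Z:F^{0,1}\to F^{1,0}$ is invertible whenever $d\tilde f(Z)\ne0$.

Label the factors so that $d\tilde f|_{E_1}\not\equiv0$. Then $F_2=0$. Hence $F_1\neq0$, and so $d\tilde f|_{E_2}\equiv0$. If $p=1$, then $E_2=0$ as well, a contradiction. If $p\ge2$, the critical set of $\tilde f$ on $\tilde M$ is a non-empty union of $M_2$-slices. These slices are tangent to $E$, so $f$ has a positive-dimensional critical set on $S$, again a contradiction. ∎

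**Proof of Theorem 1.** Parts (a) and (b), including their finite-volume versions, follow from Propositions 9 and 11. The complete case with $\lambda\ge0$ follows from Lemma 3.

For (c), both eigenvalues are negative, so either eigenbundle can play the role of $F$. If one eigenbundle is holomorphic, Proposition 10 gives the splitting. If one has rank one, Proposition 5 shows that the other is holomorphic, and Proposition 10 applies to that one. ∎

**Proof of Corollary 2.** If $n\le3$, one eigenbundle has rank one, so $M$ splits whenever $\mu\ne0$. The case $n=2$, $\mu=0$ is contained in [ADM, Theorem 2]. Together with rescalings of the examples in Proposition 11, this proves statements 1 and 2.

For statement 3, the case of non-negative scalar curvature is Sekigawa's theorem [Se]. So assume the scalar curvature is negative. Let $I\ne\pm J$ be an almost Kähler structure commuting with $J$. Rescaling the metric on one eigenbundle of $IJ$ gives a Kähler metric with two distinct constant negative Ricci eigenvalues. This metric splits exactly when $I$ is integrable [ADM, Corollary 1]. Hence $I$ is integrable.

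For $n=2$, every orthogonal almost complex structure of the opposite orientation commutes with $J$. If $I$ has the same orientation as $J$, its fundamental form is self-dual and harmonic. It therefore equals $c\,\omega+\operatorname{Re}\zeta$, where $c$ is constant and $\zeta$ is a holomorphic 2-form of constant length. Since $c_1(M)\ne0$, we get $\zeta=0$ and $I=\pm J$. ∎
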